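\documentclass[12pt]{amsart}
\usepackage{amssymb, array, booktabs}
\usepackage[margin=27mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LK}{\Lambda_{K3}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{The uniruled moduli spaces of polarized $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space $\F_g$ of polarized $K3$ surfaces of genus $g$
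is uniruled if and only if $g\le 40$ or $g=42,45,46,48$.
We also decide whether $\F_g$ is of general type for every $g\ne 57,60,62$.
The first genus of general type is $47$, and $\F_{49}$ and $\F_{56}$ have
intermediate Kodaira dimension.
The proof restricts modular forms to pencils with reducible base curve
on the Fano threefolds of genus $12$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\F_g$ be the moduli space of primitively polarized complex $K3$ surfaces
of genus $g\ge2$, rational double points being allowed.
It is a modular variety of dimension $19$.
Its birational type has been approached from two sides.
Projective models show that $\F_g$ is unirational for most $g\le22$
(see \cite{Mu2}, \cite{FV}, \cite{Me} and the references there),
and a volume computation shows that it is uniruled for $g\le16$
(\cite{Pe}, \cite{BBFW}).
Borcherds products, on the other hand, supply canonical forms.
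After the work of Kond\=o \cite{Ko},
Gritsenko--Hulek--Sankaran \cite{GHS} proved that
\begin{equation}\label{eq:GHS}
\kappa(\F_g)\ge0 \quad\text{for } g\ge41,\ g\ne42,45,46,48,
\end{equation}
and that $\F_g$ is of general type for
\begin{equation}\label{eq:GT}
g=47,\ 51,\ 53,\ 55,\ 58,\ 59,\ 61 \quad\text{and}\quad g\ge63,
\end{equation}
the case $g=53$ being added in \cite{PS}.
As far as we know, the literature contains no nontrivial upper bound for
$\kappa(\F_g)$ with $g\ge23$.
Our main result says that \eqref{eq:GHS} is optimal.

\begin{theorem}[\S\ref{ssec:uniruled}]\label{thm:1}
The space $\F_g$ is uniruled if and only if $g\le40$ or $g=42,45,46,48$.
\end{theorem}

So the last uniruled genus is $48$, and it comes just after a genus of
general type.
The same method shows that \eqref{eq:GT} misses at most three genera.

\begin{theorem}[\S\ref{ssec:notGT}]\label{thm:2}
For $g=41,43,44,49,50,52,54,56$ we have $0\le\kappa(\F_g)<19$.
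For $g=49,56$ we have $0<\kappa(\F_g)<19$.
\end{theorem}

The resulting picture is as follows.

\begin{center}
\begin{tabular}{ll}\toprule
$\F_g$ & $g$\\ \midrule
uniruled & $\le40$, $42$, $45$, $46$, $48$\\
$0\le\kappa<19$ & $41$, $43$, $44$, $49$, $50$, $52$, $54$, $56$\\
general type & $47$, $51$, $53$, $55$, $58$, $59$, $61$, $\ge63$\\
$\kappa\ge0$, general type undecided & $57$, $60$, $62$\\ \bottomrule
\end{tabular}
\end{center}

\noindent
We do not determine the exact value of $\kappa$ in the second row.

Theorem \ref{thm:1} confirms a prediction of Peterson \cite{Pe}.
He located the canonical class, by computer, with respect to a cone of
Noether--Lefschetz divisors, and arrived at the same list under the hypothesis
that this is the whole effective cone.
Under that hypothesis he also obtained $\kappa<19$ for
$g=41,43,44,49,50,56,57$.
We use neither the hypothesis nor his computation.

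Our starting point is the paper \cite{Ma} of Ma.
He compared Mukai models with Borcherds products on the moduli space $\F_{g,n}$
of $n$-pointed $K3$ surfaces, in order to find the value of $n$ at which the
Kodaira dimension becomes nonnegative.
Together with his results, Theorem \ref{thm:1} gives this value in all large
genera.

\begin{corollary}[\S\ref{ssec:Borcherds}]\label{cor:pointed}
Let $g\ge43$ and $n\ge0$.
Then $\kappa(\F_{g,n})=-\infty$ if and only if $n=0$ and $g=45,46,48$.
\end{corollary}

One of the genera in which Ma's two bounds meet is $12$.
There the $K3$ surfaces move in the anticanonical system $\proj^{13}$ of a Fano
threefold $Y$, and the Borcherds product has weight $33=19+14$.
We show that this single Mukai model controls all the genera in
Theorems \ref{thm:1} and \ref{thm:2}.

The idea is the following.
Suppose that a $K3$ surface in $Y$ has a hyperplane section with three
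components.
They span a lattice $P$ of rank $3$, and the pencil through this curve is a
rational curve $R$ which moves in the moduli space of $P$-polarized $K3$
surfaces.
Another vector of $P$ maps this moduli space into $\F_g$, with codimension $2$.
The normal bundle of a Heegner divisor in the period domain is the inverse of
the Hodge bundle, so each of the two normal directions has degree $-1$ on $R$.
But Heegner divisors cross themselves in the quotient, and $R$ recovers one unit
whenever it meets another branch.
If this happens in both directions, then $R$ behaves like a movable curve on
$\F_g$.
For $g=45,46,48$ we use two pencils which compensate each other.

Behind this is the principle that a curve which moves in a prime divisor, and
meets it nonnegatively, is nef.
This is familiar from moduli of curves (see, e.g., \cite{AB}).
Self-intersections of Heegner divisors were used for a different purpose in
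\cite{BFZ}.
We implement the principle by the quasi-pullback of modular forms \cite{BKPS},
in a way which needs no information on the singular members of $R$.

In \S\ref{sec:modular} we isolate a property of pluricanonical forms which
survives quasi-pullback.
In \S\ref{sec:V22} we determine which $K3$ surfaces lie on a Fano threefold of
genus $12$.
In \S\ref{sec:pencil} we derive the basic inequality, and in \S\ref{sec:proof}
we apply it genus by genus.

\section{Modular forms}\label{sec:modular}

In this section $M$ is an even lattice of signature $(2,n)$ with $n\ge4$.
The results needed later are Lemmas \ref{lem:pluri} and \ref{lem:qp}.

\subsection{Regular modular forms}

Let $\D_M$ be one of the two components of the period domain of $M$, and let
$\D_M^\bullet\subset M_\C-\{0\}$ be the cone over it.
Let $\Gamma_M$ be the group of isometries which preserve $\D_M$ and act
trivially on $M^\vee/M$.
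A \emph{modular form} of weight $k$ is a $\Gamma_M$-invariant holomorphic
function $F$ on $\D_M^\bullet$ which is homogeneous of degree $-k$.
If $F$ is a cusp form, then $|F(\omega)|^2(\omega,\bar\omega)^k$ is bounded.

Let $\Omega_M$ be the $n$-form on $\D_M^\bullet$ obtained by contracting the
residue $(n+1)$-form of the quadric cone with the Euler vector field.
It is invariant under $\Gamma_M$ up to sign.
For a holomorphic map $\omega$ to $\D_M^\bullet$ and a unit $u$ we have
$(u\omega)^*\Omega_M=u^n\omega^*\Omega_M$.

Let $\U$ be the unit disc.
A \emph{test map} is a multivalued holomorphic map
$\omega\colon\U^*\times\U^{n-1}\to\D_M^\bullet$ such that its monodromy is a
quasi-unipotent element of $\Gamma_M$ and $(\omega,\bar\omega)$ has a positive
lower bound.

\begin{definition}
Let $m>0$ be even.
A modular form $F$ is \emph{$m$-regular} if, for every test map $\omega$, the
$m$-canonical form $F(\omega)(\omega^*\Omega_M)^{\otimes m}$ extends
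holomorphically over $\U^n$.
\end{definition}

Let $X$ be a smooth projective model of $\Gamma_M\backslash\D_M$ which maps to
the Baily--Borel compactification.
Let $\lambda$ be the pullback to $X$ of the $\Q$-line bundle of modular forms of
weight $1$. It is big and semiample.

\begin{lemma}\label{lem:pluri}
Let $m>0$ be even, and let $j\ge0$ be such that $j\lambda$ is a line bundle
generated by modular forms.
Then a section of $mK_X+j\lambda$ pulls back to $F\Omega_M^{\otimes m}$,
where $F$ is an $m$-regular modular form of weight $nm+j$.
\end{lemma}

\begin{proof}
Pluricanonical forms pull back holomorphically under meromorphic maps of
manifolds, so $F$ is a modular form of the stated weight.
Let $\omega$ be a test map. We may assume $\omega^*\Omega_M\ne0$.
By Borel's extension theorem \cite{Bo}, $\omega$ induces a meromorphic map
$\U^n\dashrightarrow X$, which is holomorphic in codimension $1$.
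Locally on $X$ our section is the product of an $m$-canonical form and a modular
form $f$. So it suffices to see that $f(\omega)$ extends holomorphically.
Fix a cusp form $f_0\ne0$.
For each $N\ge0$ the function $f(\omega)^Nf_0(\omega)$ is bounded, because
$f^Nf_0$ is a cusp form.
Hence $f(\omega)$ is meromorphic and has no pole.
\end{proof}

\subsection{Quasi-pullback}

Let $v\in M_\Q$ be a vector with $v^2<0$, and put $M'=v^\perp\cap M$.
Extension by the identity on $v$ gives $\Gamma_{M'}\subset\Gamma_M$.
For a modular form $F\ne0$ of weight $k$, we write $\ord_vF$ for its vanishing
order along $\D_{M'}=v^\perp\cap\D_M$.
The quasi-pullback (\cite{BKPS})
\[
F_v=\bigl(F/(v,\cdot)^{\ord_vF}\bigr)\big|_{\D^\bullet_{M'}}
\]
is a nonzero modular form for $M'$ of weight $k+\ord_vF$.

\begin{lemma}\label{lem:qp}
If $F$ is $m$-regular, so is $F_v$.
\end{lemma}

\begin{proof}
Let $\omega$ be a test map for $M'$ with monodromy $T$.
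We first find an eigenvector $e\in M'_\C$ of $T$ such that
\begin{equation}\label{eq:e}
e^2=0,\qquad (e,\bar e)\ge0,\qquad |(e,\bar\omega)|\le|(e,\omega)|\ne0 .
\end{equation}
If $T$ has finite order, we take a fixed point $[e]$ of $T$ in $\D_{M'}$.
Otherwise let $N\ne0$ be the logarithm of a unipotent power of $T$.
The image of the last nonzero power of $N$ is a $T$-stable isotropic subspace of
$M'_\Q$, and we take an eigenvector $e$ in its complexification.
In both cases the first two conditions hold, and $\operatorname{Re}e$,
$\operatorname{Im}e$ span a positive semidefinite subspace.
This subspace projects injectively to the positive plane spanned by
$\operatorname{Re}\omega$, $\operatorname{Im}\omega$.
If it is a line, the last condition in \eqref{eq:e} holds with equality.
If it is a plane, then $|(e,\omega)|^2-|(e,\bar\omega)|^2$ never vanishes, being
a constant multiple of the determinant of the pairing between the two planes.
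It is then positive after possibly replacing $e$ by $\bar e$.

Put $\eta=e/(e,\omega)$. This has monodromy $T$ and $(\eta,\omega)=1$.
With a new variable $z$ we set
\[
\tilde\omega=\omega+zv-\tfrac12z^2v^2\,\eta .
\]
Then $\tilde\omega^2=0$, and \eqref{eq:e} gives
$(\tilde\omega,\bar{\tilde\omega})\ge(\omega,\bar\omega)-2|v^2||z|^2$.
So $\tilde\omega$ is a test map for $M$ when $z$ ranges over a small disc.
We have $(v,\tilde\omega)=v^2z$, and along $z=0$ the form
$\tilde\omega^*\Omega_M$ is a nonzero constant multiple of
$dz\wedge\omega^*\Omega_{M'}$.
Therefore $F_v(\omega)(\omega^*\Omega_{M'})^{\otimes m}$ is, up to a constant,
the coefficient of $z^{\ord_vF}(dz)^{\otimes m}$ in
$F(\tilde\omega)(\tilde\omega^*\Omega_M)^{\otimes m}$.
The latter extends holomorphically, hence so do its Taylor coefficients.
\end{proof}

\section{$K3$ surfaces on Fano threefolds of genus $12$}\label{sec:V22}

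By a $V_{22}$ we mean a smooth Fano threefold $Y$ with
$\operatorname{Pic}Y=\Z K_Y$ and $(-K_Y)^3=22$.
In this section we show that the only obstruction for a $K3$ surface of genus
$12$ to lie on a $V_{22}$ comes from Brill--Noether theory.
This is what Mukai's work leads one to expect.
Closely related results are in \cite{GLT} and \cite{KLPZ}, but we need
surjectivity on loci of codimension $3$, so we give a proof.

We use the following known facts.
Let $B\subset G(3,\bigwedge^2(\C^7)^\vee)$ be the open set of nets of skew forms
whose zero locus in $G(3,7)$ is smooth of dimension $3$.

\begin{enumerate}
\item[(V1)]
These zero loci give a bijection between the ${\rm PGL}_7$-orbits in $B$ and the
isomorphism classes of $V_{22}$.
A $K3$ surface of genus $12$ and Picard number $1$ is an anticanonical divisor of
a $V_{22}$, and the pair is unique up to isomorphism (\cite{Mu1}, \cite{BKM}).
\item[(V2)]
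If $S\in|-K_Y|$ has at worst rational double points and $h=-K_Y|_S$, then
$\Def(Y,S)\to\Def(S,h)$ is smooth of relative dimension $h^{1,2}(Y)=0$
(\cite{Be} for smooth $S$, and \cite[\S1.2]{KLPZ} in general).
\item[(V3)]
The $V_{22}$ with infinite automorphism group depend on one parameter
(\cite{KPS}).
\item[(V4)]
The group $\operatorname{Pic}(\F_{12})_\Q=\Cl(\F_{12})_\Q$ has rank $11$
(\cite{BLMM} and the formula of \cite{Br}; see also \cite{GLT}).
\end{enumerate}

For $0\ne s\in H^0(-K_Y)$ let $\omega_s$ be the residue of $1/s$ on the integral
surface $S=\{s=0\}$.
It is homogeneous of degree $-1$ in $s$.
By Fatou's lemma, the function
\begin{equation}\label{eq:norm}
(Y,s)\longmapsto\int_{S_{\rm reg}}\omega_s\wedge\bar\omega_s\ \in\ (0,\infty]
\end{equation}
is lower semicontinuous.
It is finite exactly when $S$ has at worst rational double points.

We put
\[
\Sigma=\{(1,0),\dots,(6,0),\ (7,2),\ (8,2),\ (9,2),\ (10,4),\ (11,4)\}.
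\]
A point $(S,h)$ of $\F_{12}$ is called \emph{special} if the minimal resolution
of $S$ has a divisor class $x$ with $((x,h),x^2)\in\Sigma$.
The pairs in $\Sigma$ correspond to the even hyperbolic lattices of rank $2$
containing $h$ of discriminant less than $44$.
So the special locus is the union of $11$ irreducible Heegner divisors.

\begin{proposition}\label{prop:V22}
A $K3$ surface $(S,h)\in\F_{12}$ is an anticanonical divisor of a $V_{22}$ if and
only if it is not special. The pair $(Y,S)$ is then unique.
\end{proposition}

\begin{proof}
Let $\X\to B$ be the $\proj^{13}$-bundle of anticanonical divisors, and let
$\X^\circ$ be the open set of those with at worst rational double points.
Its complement has codimension $\ge2$ in each fiber, by the existence of
Lefschetz pencils.
Let $V$ be the image of the period map $\X^\circ\to\F_{12}$.
It is open by (V2).

\emph{Step 1: $V$ contains no special point.}
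Let $S\subset Y$ be in $\X^\circ$.
A very general $S'\in|-K_Y|$ has Picard group $\Z h$, so the smooth curve
$C=S\cap S'$ is Brill--Noether general by \cite{La}.
A class $x$ on $S$ as above would give, by Riemann--Roch,
\[
h^0(x|_C)\,h^1(x|_C)\ge h^0(x)\,h^0(h-x)\ge14>12,
\]
which is impossible.

\emph{Step 2: the complement of $B$ has at most two irreducible components.}
The zero locus of a net $N$ fails to be transversal at a point
$W\subset\C^7$ if and only if some nonzero tensor
$\sum\sigma_i\otimes\beta_i\in N\otimes\bigwedge^2W$ contracts to zero in
$(\C^7)^\vee\otimes W$.
If the tensor has rank $1$, then $\sigma_1$ has rank $\le4$.
If it has rank $2$, we can write $\beta_i=w_i\wedge w_3$ for a basis $(w_i)$ of
$W$.
Then $\sigma_1$ and $\sigma_2$ both kill $w_3$, and their pencil again contains a
form of rank $\le4$.
Conversely, let $\sigma_1\in N$ have rank $\le4$.
Its kernel contains an $N$-isotropic plane, and this plane lies in an
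$N$-isotropic $3$-space, so $N\notin B$.
The nets containing a form of rank $\le4$ make up an irreducible set.
Finally, a tensor of rank $3$ means that $\sigma_i(w_j,\cdot)=\sigma_j(w_i,\cdot)$
for suitable bases of $N$ and $W$.
For fixed $(w_i)$ these equations and the isotropy of $W$ are linear in
$(\sigma_i)$. So such nets also make up an irreducible set.

\emph{Step 3: counting divisors.}
Let $\nu$ be the number of prime divisors of $\F_{12}$ disjoint from $V$.
By Step 1 we have $\nu\ge11$. Consider the exact sequence
\[
\mathcal O(V)^*/\C^*\to\Z^\nu\to\Cl(\F_{12})\to\Cl(V)\to0 .
\]
The Hodge class is nonzero in $\Cl(V)_\Q$, since $V$ contains the images of
Lefschetz pencils.
A unit on $V$ is constant on the fibers of $\X^\circ\to B$, so it comes from $B$.
By Step 2 the group $\mathcal O(B)^*/\C^*$ has rank $\le1$, with equality only if
the complement of $B$ is the union of two divisors.
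Now (V4) forces equality, and $\nu=11$.
Thus $B$ is affine, and the only divisors disjoint from $V$ are the special ones.

\emph{Step 4: conclusion.}
Given a non-special point of $\F_{12}$, choose a cusp form $f$ which vanishes on
the special locus but not at this point.
Then $f(\omega_s)$ extends to a section of a positive power of $\mathcal O(1)$ on
$\X$.
By the properties of \eqref{eq:norm}, this section vanishes outside $\X^\circ$.
Hence its nonvanishing locus $\X_f$ is an affine open subset of $\X^\circ$.
By (V1) and (V2), each ${\rm PGL}_7$-orbit in $\X_f$ is open in its fiber over
$\F_{12}$, and therefore also closed.
So we have an affine geometric quotient $\X_f/{\rm PGL}_7$, which maps
quasi-finitely and birationally to $\{f\ne0\}\subset\F_{12}$.
By Zariski's main theorem this map is an open immersion.
The complement of an affine open subset has pure codimension $1$, so it is empty
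by Step 3.
\end{proof}

\section{Pencils with reducible base curve}\label{sec:pencil}

In this section we turn the anticanonical systems of the $V_{22}$ into an
inequality for modular forms on $\F_g$.
The main result is Theorem \ref{thm:ineq}.
A \emph{root} is a vector of square $-2$.
We use freely that an even hyperbolic lattice of rank $\le4$ has a primitive
embedding into the $K3$ lattice $\LK$, unique up to isometries preserving the
orientation of the positive $3$-spaces (\cite{Ni}).

\subsection{The lattices}

Let $(a,b,c)$ be one of the triples of positive integers in Table \ref{tab:P},
and put $\varepsilon=14-a-b-c$.
Let $P\subset\LK$ be a primitive sublattice with a basis $C_0,C_1,C_2$ whose Gram
matrix is
\[
\begin{pmatrix}2\varepsilon-2&a&b\\ a&-2&c\\ b&c&-2\end{pmatrix}.
\]
We put $\Delta=\det P$, $h=C_0+C_1+C_2$ and $e_i=(h,C_i)$.
Then $h^2=22$ and $1\le e_i\le11$.

For $y\in\LK$ we write $t(y)=(t_0,t_1,t_2)$, where $t_i=(y,C_i)$.
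These coordinates identify $P^\vee$ with $\Z^3$, and $P$ with the span of the
rows of the Gram matrix.
We put
\[
Q(t)=-\Delta\cdot(t,t),\qquad \Delta(y)=-\Delta\cdot y^2-Q(t(y)).
\]
Thus $-\Delta(y)/\Delta$ is the square of the projection of $y$ to $P^\perp_\Q$.

\begin{table}[ht]
\caption{The lattices $P$. Here $s=t_1+t_2$.}\label{tab:P}
\small
\begin{tabular}{lccl}\toprule
$(a,b,c)$&$\varepsilon$&$\Delta$&$Q(t)$\\ \midrule
$(a,b,2)$, $a+b=11$&1&242&$(bt_1-at_2)^2-44t_0s$\\
$(5,5,3)$&1&250&$5t_0^2+25(t_1-t_2)^2-50t_0s$\\
$(6,6,2)$&0&288&$36(t_1-t_2)^2-4s^2-48t_0s$\\
$(7,4,3)$&0&308&$5t_0^2+12t_1^2+45t_2^2-52t_0t_1-58t_0t_2-68t_1t_2$\\
$(6,5,3)$&0&312&$5t_0^2+21t_1^2+32t_2^2-54t_0t_1-56t_0t_2-72t_1t_2$\\
$(4,4,6)$&0&320&$32t_0^2+20(t_1-t_2)^2-8s^2-64t_0s$\\ \bottomrule
\end{tabular}
\end{table}

\begin{definition}
A vector $x\in\LK$ is \emph{obstructing} if one of the following holds.
\begin{enumerate}
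\item[(a)] $((x,h),x^2)\in\Sigma$.
\item[(b)] $x$ is a root, and $(x,C_i)<0$ and $0<(x,h)<e_i$ for some $i$.
\item[(c)] $x$ is a root, $(x,h)=0$, and $t(x)$ is not a permutation of $(1,-1,0)$.
\end{enumerate}
A vector $y\in\LK$ is \emph{admissible} if $\Delta(y)>\Delta/2$, $2t(y)\notin P$,
and the lattice $P[y]=P+\Z y$ is primitive and contains no obstructing vector.
\end{definition}

Any $t\in\Z^3$ and any even integer which give $\Delta(y)>0$ are realized as
$t(y)$ and $y^2$ by some $y$ with $P[y]$ primitive.
We always specify $y$ in this way.

\begin{lemma}\label{lem:P}
The lattice $P$ contains no obstructing vector and no root orthogonal to $h$.
If $y$ is admissible, $P[y]$ contains at most one pair $\pm E$ of roots
orthogonal to $h$.
\end{lemma}

\begin{proof}
The form $\delta(x)=(x,h)^2-22x^2$ is positive definite on $P/\Z h$.
In all our cases $e_ie_j\le22(C_i,C_j)$ for $i\ne j$, so $C_0,C_1,C_2$ is an
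obtuse superbase.
Hence the $\pm C_i$ are the three shortest pairs of primitive vectors.
Also $45\le\delta(C_i)\le144$.
This excludes the vectors in (a), which have $0<\delta\le37$, and the roots
orthogonal to $h$, which have $\delta=44$.
It also shows that a vector with $\delta(x)<\delta(C_i)$ and $0<(x,h)<e_i$ must
be some $C_j$ with $j\ne i$.
Let $x\in P$ be as in (b).
If $C_i^2=-2$, this applies to $x$ and contradicts $(x,C_i)<0$.
If $C_i^2=0$, it applies to $C_i-x$ and contradicts $(C_i-x)^2\ge0$.

A root $E\in P[y]$ orthogonal to $h$ has $0<\Delta(E)\le2\Delta$, so
$E\equiv\pm y$ mod $P$.
Let $E\ne E'$ be two such roots with $E-E'\in P$.
Since $Q\le144$ on the permutations of $(1,-1,0)$, and $Q$ is positive definite
on $h^\perp$, we have $Q(t(E-E'))\le576<4\Delta$.
So $E-E'$ is a root of $P$ orthogonal to $h$, which does not exist.
\end{proof}

\subsection{The linear systems}

Let $M=P^\perp$, which has signature $(2,17)$.
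A point $u\in\D_M$ is the period of a marked $K3$ surface $\tilde S_u$ on which
$h$ is nef.
Let $S_u$ be its contraction by $h$.
We call $u$ \emph{good} if the Picard lattice of $\tilde S_u$ is $P$, or $P[y]$
with $y$ admissible.

\begin{lemma}\label{lem:curves}
Let $u$ be good.
Then $h^0(C_1)=h^0(C_2)=1$ and $h^0(C_0)=1+\varepsilon$ on $\tilde S_u$.
If $S_u$ is smooth, a general member of each $|C_i|$ is a smooth irreducible
curve.
Otherwise $S_u$ has a single node, and the sum of general members of the $|C_i|$
is a reduced divisor containing the exceptional curve.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:P} there is at most one exceptional curve $E$.
If it exists, there is exactly one $j$ with $(E,C_j)=-1$.
We then put $C_j'=C_j-E$, which is the reflection of $C_j$ in $E$.
In all other cases we put $C_i'=C_i$.
Thus $(C_i',E)\ge0$ and $h^0(C_i')=h^0(C_i)$.

Suppose that a $(-2)$-curve $x\ne C_i'$ has $(x,C_i')<0$.
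Then $x\ne E$ and $0<(x,h)\le e_i$.
If $(x,h)=e_i$, then $x=C_i'-lE$ with $l>0$.
The equation $x^2=-2$ then gives $(C_i')^2=(C_i',E)=0$, contrary to
$(x,C_i')<0$.
If $(x,h)<e_i$, then $x$ or its reflection in $E$ is obstructing.
So there is no such $x$.
It follows that $C_i'$ is the class of a smooth rational curve or of an elliptic
pencil, which proves the lemma.
\end{proof}

Let $u_0$ be good.
By Proposition \ref{prop:V22} and (V2), the surfaces $S_u$ for $u$ in a small
neighborhood $U$ of $u_0$ lie on a holomorphic family $Y_u$ of $V_{22}$.
Let
\[
\Pi_u\subset|-K_{Y_u}|
\]
be the linear system spanned by $S_u$ and the members whose pullback to
$\tilde S_u$ contains the divisor $C_1+C_2$.
By Lemma \ref{lem:curves}, the $\Pi_u$ form a $\proj^{1+\varepsilon}$-bundle
over $U$.

Assume that ${\rm Aut}(Y_{u_0})$ is finite.
By (V3), this holds outside a countable union of subvarieties of dimension
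$\le14$.
We have the following local picture.
The map
\[
U\to\Def(S_{u_0},h)\simeq\Def(Y_{u_0},S_{u_0})
\]
is an embedding.
Indeed, in the nodal case $\Def(S_{u_0},h)$ is locally the quotient of the period
domain of genus $12$ by the reflection in $E$, and the direction of $E$ is not
tangent to $\D_M$ because $E\notin M$.
The germ of $\Pi_u$ at $S_u$ also embeds in $\Def(Y_{u_0},S_{u_0})$, as
$H^0(T_{Y_u})=0$.
When $S_u$ is smooth, this germ lies in $U$, because the classes $h,C_1,C_2$ stay
algebraic along it.
By continuity it lies in $U$ for every $u$.
Thus the $\Pi_u$ are the leaves of a foliation of $U$.

\begin{lemma}\label{lem:horizontal}
Let $y$ be admissible and let $u_0$ be a very general point of
$y^\perp\cap\D_M$.
Then every leaf near $u_0$ meets $y^\perp$ in a nonempty hypersurface.
\end{lemma}

\begin{proof}
It suffices to show that the leaf through $u_0$ is not contained in $y^\perp$.
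Take a general pencil in $\Pi_{u_0}$ through $S=S_{u_0}$.
By Lemma \ref{lem:curves} its base curve is reduced.

Suppose first that $S$ has a node.
The exceptional curve has multiplicity $1$ in the pullback of the base curve, so
the other members of the pencil are smooth at the node.
By Bertini's theorem, and because the base curve is reduced, the members near $S$
are then smooth.
So they leave $y^\perp=E^\perp$.

Suppose next that $S$ is smooth and that the leaf lies in $y^\perp$.
Then a very general member of the pencil has Picard lattice $P[y]$.
The monodromy of the pencil acts on this lattice and fixes $P$.
If it moved $y$ to $y'\ne y$, then $y+y'$ would be an element of $P$ with
coordinates $2t(y)$, which is excluded.
So $y$ is invariant, and a multiple of $y$ is the class of a divisor on the
generic member.
The closure of this divisor in $Y_{u_0}$ is equivalent to a multiple of $h$.
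Restricting back, we find that a multiple of $y$ is a combination of $h$ and the
components $C_i$ of the base curve. This contradicts $y\notin P_\Q$.
\end{proof}

\begin{proposition}\label{prop:M}
Let $y_0,\dots,y_l$ be admissible vectors with distinct values $\Delta(y_i)$.
If $G\ne0$ is an $m$-regular modular form of weight $k$ for $M$, then
\[
k\ge(19+\varepsilon)m+\sum_i\ord_{y_i}G .
\]
Here $\ord_{y_i}$ is the vanishing order along $y_i^\perp\cap\D_M$.
\end{proposition}

\begin{proof}
Take a very general point of $\D_M$ and a small polydisc $W$ through it, of
dimension $16-\varepsilon$, transversal to the foliation.
Let $\mathcal I\simeq W\times\proj^{1+\varepsilon}$ be the union of the complete
linear systems $\Pi_u$, $u\in W$.
On the locus of smooth members, the periods of $\omega_s$ give a multivalued map
to $\D_M^\bullet$, once a local equation $s$ is chosen.
Its monodromy fixes $h,C_1,C_2$, so it lies in $\Gamma_M$.
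The induced map to $\D_M$ is a local isomorphism along $W$.
Since $\omega_s$ has degree $-1$ in $s$, the expression
\[
\sigma=G(\omega_s)(\omega_s^*\Omega_M)^{\otimes m}
\]
is a nonzero section of $K_{\mathcal I}^{\otimes m}\otimes\mathcal O(k-17m)$ over
this locus.

Near a general point of a divisor of singular members, $\omega_s$ is a test map.
Indeed, the local monodromy is quasi-unipotent, and \eqref{eq:norm} is locally
bounded away from zero.
As $G$ is $m$-regular, $\sigma$ extends over $\mathcal I$.
Its restriction to a general $\Pi_u$ is a nonzero form of degree
\[
k-17m-(2+\varepsilon)m .
\]

By the uniqueness in Proposition \ref{prop:V22}, the $\Pi_u$ belong to one
irreducible algebraic family.
So Lemma \ref{lem:horizontal} implies that a very general $\Pi_u$ contains, for
each $i$, a hypersurface whose very general point has Picard lattice $P[y_i]$.
(The loci of Picard number $\ge5$ have codimension $2$ in $\D_M$, hence also in a
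very general leaf.)
These hypersurfaces are distinct because the $\Delta(y_i)$ are.
Near a very general point of the $i$-th one, the period map to $\D_M^\bullet$ is
single-valued and holomorphic by the local picture above.
Hence $\sigma$ vanishes there to order $\ge\ord_{y_i}G$.
Comparing with the degree, we obtain the inequality.
\end{proof}

\subsection{The inequality on $\F_g$}

Put $d=g-1$. We fix a primitive vector $L\in\LK$ with $L^2=2d$ and put
$\Lambda_g=L^\perp$, so that $\F_g=\Gamma_{\Lambda_g}\backslash\D_{\Lambda_g}$.
If $L,y$ is a basis of a primitive hyperbolic sublattice, we call
\[
(r,A)=\bigl((L,y),\ (L,y)^2-2d\,y^2\bigr)
\]
the \emph{type} of $y$.
Vectors of the same type are equivalent under $\Gamma_{\Lambda_g}$.
Hence the vanishing order of a modular form along $y^\perp$ depends only on the
type.

Now let $P$ contain $L$, and let $\gamma\in P$ be such that $T=\Z L+\Z\gamma$ is
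primitive of rank $2$.
Let $\xi\in P^\vee$ be a primitive vector orthogonal to $T$.
It is the cross product of the coordinate vectors of $L$ and $\gamma$ in the
basis $(C_i)$.
If $\gamma$ has type $(r,A)$, then $Q(\xi)=A$.
We define $y_0$ by
\begin{equation}\label{eq:y0}
t(y_0)=2\xi,\qquad y_0^2=-4,\qquad\text{so that}\qquad\Delta(y_0)=4(\Delta-A).
\end{equation}

\begin{theorem}\label{thm:ineq}
Suppose that $y_0$ and further vectors $y_1,\dots,y_l$ are admissible, with
distinct values $\Delta(y_0),\dots,\Delta(y_l)$.
If $F\ne0$ is an $m$-regular modular form of weight $k$ for $\Lambda_g$, then
\[
k+\ord_\gamma F\ \ge\ (19+\varepsilon)m+\sum_{i=1}^l\ord_{y_i}F .
\]
\end{theorem}

\begin{proof}
Choose $\beta\in P$ with $(\xi,\beta)=1$, so that $P=T+\Z\beta$.
Let $F'$ be the quasi-pullback of $F$ to $T^\perp$, and let $G$ be the
quasi-pullback of $F'$ to $M$.
By Lemma \ref{lem:qp}, $G$ is $m$-regular.
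Its weight is $k+\ord_\gamma F+\ord_\beta F'$.

The vector $\beta'=\beta+y_0$ has the same square as $\beta$ and the same pairing
with $T$, and $T+\Z\beta'$ is primitive.
So an element of $\Gamma_{T^\perp}$ takes $\beta$ to $\beta'$, and $F'$ is
divisible by $(\beta',\cdot)^{\ord_\beta F'}$.
On $\D_M^\bullet$ we have $(\beta',\cdot)=(y_0,\cdot)\ne0$.
Therefore
\[
\ord_{y_0}G\ge\ord_\beta F' .
\]
In the same way $\ord_{y_i}G\ge\ord_{y_i}F$ for $i\ge1$.
Now apply Proposition \ref{prop:M} to $G$ and cancel $\ord_\beta F'$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

It remains to find suitable vectors in each genus.
In \S\ref{ssec:obstructing} we list the obstructing vectors, and in
\S\ref{ssec:data} we give the admissible vectors to be used.
The theorems are deduced in \S\S\ref{ssec:uniruled}--\ref{ssec:Borcherds}.

\subsection{Obstructing vectors}\label{ssec:obstructing}

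We say that $x$ and $x'$ are \emph{equivalent} if $x'\equiv\pm x$ mod $P$.
Note that $t=0$ gives an obstructing vector of kind (c) with $\Delta(x)=2\Delta$.

\begin{lemma}\label{lem:list}
Let $x$ be obstructing and $t=t(x)\ne0$.

$(1)$ Let $\Delta=242$ and $\Delta(x)\ge340$.
Then either $\Delta(x)$ has the form $396-u^2$ or $352-u^2$ with $u\in\Z$, or
$\Delta(x)=363$ and $t\equiv(j,-1,1)$ mod $P$ with $j\not\equiv0,a$ mod $11$.

$(2)$ In the other cases, Table \ref{tab:obs} lists all $x$ for which $\Delta(x)$
reaches the stated bound, up to equivalence and, when $a=b$, up to exchanging
$t_1$ and $t_2$.

In particular, $\Delta(x)\le2\Delta$ for every obstructing vector.
\end{lemma}

\begin{table}[ht]
\caption{Obstructing vectors, written as $t(x)_{\Delta(x)}$.}\label{tab:obs}
\small
\begin{tabular}{cc>{\raggedright\arraybackslash}p{118mm}}\toprule
$\Delta$&bound&\\ \midrule
250&420&none\\ \midrule
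288&432&
(a) $(2,2,2)_{448}$, $(3,2,1)_{432}$, $(4,3,2)_{448}$, $(5,2,2)_{448}$,
$(3,3,3)_{432}$, $(5,3,3)_{432}$\newline
(b) $(-1,1,1)_{496}$, $(-1,2,1)_{432}$, $(-1,2,2)_{448}$, $(-1,3,3)_{432}$,
$(2,-1,0)_{448}$, and $(j,-1,1)_{432}$ for $1\le j\le5$\\ \midrule
308&420&
(a) $(3,2,1)_{484}$, $(2,2,2)_{464}$, $(2,3,1)_{459}$, $(4,3,2)_{512}$,
$(3,4,2)_{483}$, $(3,3,3)_{428}$, $(5,4,2)_{435}$\newline
(b) $(-1,1,1)_{512}$, $(-1,2,0)_{459}$, $(-1,2,1)_{492}$, $(-1,3,1)_{448}$,
$(-1,2,2)_{435}$, $(-1,3,2)_{459}$, $(1,-1,1)_{492}$, $(2,-1,0)_{480}$,
$(2,-1,1)_{483}$, $(3,-1,1)_{464}$, $(4,-1,1)_{435}$, $(1,1,-1)_{480}$,
$(2,0,-1)_{435}$, $(2,1,-1)_{459}$, $(1,2,-1)_{428}$\\ \midrule
312&444&
(a) $(2,2,2)_{496}$, $(3,2,1)_{475}$, $(3,1,2)_{448}$, $(4,3,2)_{507}$,
$(3,3,3)_{492}$, $(4,2,3)_{460}$, $(5,3,3)_{448}$\newline
(b) $(-1,1,1)_{528}$, $(-1,2,1)_{483}$, $(-1,1,2)_{448}$, $(-1,2,2)_{475}$,
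$(-1,3,2)_{460}$, $(1,-1,1)_{496}$, $(2,-1,0)_{475}$, $(2,-1,1)_{483}$,
$(3,-1,1)_{460}$, $(1,1,-1)_{492}$, $(2,0,-1)_{460}$, $(2,1,-1)_{475}$,
$(3,1,-1)_{448}$\\ \midrule
320&448&
(a) $(2,2,2)_{512}$, $(1,3,2)_{468}$, $(3,3,3)_{512}$, $(2,4,3)_{500}$,
$(3,4,4)_{480}$\newline
(b) $(-1,1,1)_{512}$, $(-1,2,1)_{468}$, $(-1,2,2)_{480}$, $(1,-1,1)_{528}$,
$(0,-1,2)_{468}$, $(1,-1,2)_{500}$, $(1,-1,3)_{448}$, $(2,-1,2)_{468}$,
$(2,-1,3)_{480}$\\ \bottomrule
\end{tabular}
\end{table}

\begin{proof}
Put $r=(x,h)=t_0+t_1+t_2$, and let $\delta$ be as in the proof of
Lemma \ref{lem:P}.
The Cauchy--Schwarz inequality in the negative definite plane
$h^\perp\subset P_\Q$ gives, for each $i$,
\[
\frac{22\,\Delta(x)}{\Delta}\ \le\
\delta(x)-\frac{(re_i-22t_i)^2}{\delta(C_i)} .
\]
All our bounds exceed $5\Delta/4$.
In case (a) this leaves only $\delta(x)=36,37,33$, that is,
$(r,x^2)=(6,0),(9,2),(11,4)$.
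In case (b) it leaves only $t_i=-1$.
Indeed, if $t_i\le-2$, then $\Delta(x)/\Delta$ is at most
$2(e_i-r)^2/(44+e_i^2)\le9/8$ when $C_i^2=-2$, and at most
$2-88/e_i^2-4r/e_i<1$ when $C_i^2=0$.

(1) Put $s=t_1+t_2$ and $u=bt_1-at_2$. Then
\[
\Delta(x)=44\bigl(t_0s-\tfrac{11}{2}x^2\bigr)-u^2 .
\]
In case (a) the bracket is at most $9$, since $t_0s\le r^2/4$.
In case (b) with $t_0=-1$ it is at most $9$, since $s\ge2$.
In case (b) with $t_1=-1$ we have $u=-11-as$ and $0<t_0+s<a$.
If $s<0$, then $t_0s\le-2$ and the bracket is again at most $9$.
If $s>0$, we rewrite
\[
\Delta(x)=44\bigl(11-s(a-t_0)\bigr)-(11-as)^2
\]
and use $a-t_0\ge2$.
If $s=0$, then $\Delta(x)=363$ and $t=(t_0,-1,1)$ with $0<t_0<a$.
The case $t_2=-1$ is symmetric, and for $s=0$ it gives
$t=(t_0,1,-1)\equiv(t_0+a,-1,1)$ with $0<t_0<b$.
In case (c) we have $\Delta(x)=484-44s^2-u^2$ with $|s|\ge2$ or $|u|\ge12$, and
$|u|\ge22$ if $s=0$. So $\Delta(x)\le308$.

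(2) On each plane $t_0+t_1+t_2=r$ the function $Q$ is strictly convex, with
minimum at $\frac r{22}(e_0,e_1,e_2)$.
In case (a) we evaluate it at the lattice points around this minimum for
$r=6,9,11$.
In case (b), for each $i$ and each $r$ with $0<r<e_i$, we evaluate a convex
quadratic polynomial in one variable.
When $C_i^2=-2$, we may replace $x$ by $C_i-x$ and so assume $r\le e_i/2$.
This gives the table.
In case (c), the minimum of $Q$ is $220$, $176$, $229$, $221$, $268$ in the five
rows respectively, so $\Delta(x)=2\Delta-Q$ is below the bound.
\end{proof}

Let $P[y]$ be primitive and $\Delta(y)>\Delta/2$.
Since $\Delta(jy+p)=j^2\Delta(y)$ for $p\in P$, Lemmas \ref{lem:P} and
\ref{lem:list} show that an obstructing vector of $P[y]$ is equivalent to $y$.
Moreover, $2t(y)\in P$ implies that $\Delta$ divides $2\Delta(y)$.
We obtain the following test.

\begin{corollary}\label{cor:test}
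Let $P[y]$ be primitive, and let $\Delta(y)$ reach the bound in
Lemma \ref{lem:list}.
If $\Delta(y)$ is not among the values listed there and
$\Delta\nmid2\Delta(y)$, then $y$ is admissible.
\end{corollary}

\subsection{Admissible vectors}\label{ssec:data}

\subsubsection{The cases $d\le37$ and $d=39$}\label{sssec:small}

We choose $r$ according to $d$ mod $11$:
\begin{center}
\begin{tabular}{ccccc}\toprule
$d$ mod $11$&$0,1,2,6,9$&$3,8$&$4,7,10$&$5$\\ \midrule
$r$&1&2&3&4\\ \bottomrule
\end{tabular}
\end{center}
Then $A=4d+r^2$ is a nonzero square mod $11$.
We have $A\le141$ for $d\le35$, and $A=148,157,157$ for $d=36,37,39$.
Write $A=b^2+44j$ with $1\le b\le10$ and $j\in\Z$.
In the lattice $P$ of the triple $(11-b,b,2)$ we take
\[
L=C_0+jC_1+\Bigl(j+\frac{b-r}2\Bigr)C_2,\qquad\gamma=C_2 .
\]
Then $L^2=2d$, and $\gamma$ has type $(r,A)$.
The number $\Delta(y_0)=968-4A$ is prime to $11$, and it is $340$, $376$ or at
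least $404$. So $y_0$ is admissible by Corollary \ref{cor:test}.

Let $y$ be a root with $t(y)=(r,0,0)$.
It also has type $(r,A)$, and $\Delta(y)=484$.
The class of $(1,0,0)$ in $P^\vee/P$ has order $11$, because
$t(C_1+C_2)=(11,0,0)$.
Hence $2t(y)\notin P$.
Since the obstructing vectors with $\Delta(x)=484$ have $t(x)=0$, the vector $y$
is admissible.

\subsubsection{The other cases}

The remaining data are in Table \ref{tab:data}.
The vectors $L$ and $\gamma$ are written in the basis $(C_i)$.
All other numbers are computed from them and from $t(y)$, $y^2$, using the Gram
matrix, Table \ref{tab:P} and \eqref{eq:y0}.

\begin{table}[ht]
\caption{Data for Theorem \ref{thm:ineq}, where $d=g-1$.}\label{tab:data}
\footnotesize\setlength{\tabcolsep}{3pt}
\begin{tabular}{cccccc|cccc}\toprule
$d$&$(a,b,c)$&$L$&$\gamma$&type of $\gamma$&$\Delta(y_0)$&$t(y)$&$y^2$&type of $y$&$\Delta(y)$\\ \midrule
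38&$(2,9,2)$&$(3,2,1)$&$(1,1,0)$&$(17,137)$&420&$(3,1,6)$&2&$(17,137)$&431\\
41&$(10,1,2)$&$(6,2,-5)$&$(2,1,-2)$&$(36,148)$&376&$(6,20,8)$&14&$(36,148)$&404\\ \midrule
44&$(4,7,2)$&$(5,10,-1)$&$(1,2,0)$&$(29,137)$&420&$(8,-1,12)$&2&$(18,148)$&$363^*$\\
44&$(7,4,2)$&$(3,9,-2)$&$(1,3,-1)$&$(18,148)$&376&$(17,0,11)$&8&$(29,137)$&$363^*$\\ \midrule
45&$(5,5,3)$&$(2,4,1)$&$(1,2,0)$&$(35,145)$&420&\multicolumn{4}{c}{none}\\
45&$(7,4,3)$&$(1,6,2)$&$(0,1,0)$&$(1,181)$&508&$(1,0,0)$&$-2$&$(1,181)$&611\\
&&&&&&$(21,0,7)$&12&$(35,145)$&420\\ \midrule
47&$(6,5,2)$&$(3,9,-1)$&$(1,3,0)$&$(43,157)$&340&$(18,-1,12)$&10&$(33,149)$&$363^*$\\
47&$(6,5,3)$&$(2,1,5)$&$(1,0,2)$&$(33,149)$&652&$(13,12,1)$&18&$(43,157)$&499\\ \midrule
40&$(6,5,3)$&$(1,5,2)$&$(0,1,0)$&$(2,164)$&592&$(2,0,0)$&$-2$&$(2,164)$&604\\
42&$(4,4,6)$&$(5,2,1)$&$(1,0,0)$&$(2,172)$&592&$(0,1,0)$&$-2$&$(2,172)$&628\\
43&$(7,4,3)$&$(1,5,2)$&$(0,1,0)$&$(3,181)$&508&$(3,0,0)$&$-2$&$(3,181)$&571\\
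48&$(4,4,6)$&$(2,5,1)$&$(1,1,0)$&$(24,192)$&$512^*$&$(5,1,9)$&4&$(24,192)$&$640^*$\\
49&$(6,5,3)$&$(9,-1,5)$&$(2,0,1)$&$(34,176)$&544&$(0,26,12)$&10&$(34,176)$&540\\
51&$(4,4,6)$&$(1,4,2)$&$(0,2,1)$&$(40,172)$&592&$(8,4,8)$&14&$(40,172)$&$448^*$\\
53&$(6,5,3)$&$(4,2,1)$&$(1,1,0)$&$(32,176)$&544&$(3,7,6)$&8&$(32,176)$&444\\
55&$(6,6,2)$&$(10,4,-1)$&$(3,1,0)$&$(44,176)$&$448^*$&$(-1,21,30)$&16&$(44,176)$&$432^*$\\ \bottomrule
\end{tabular}
\end{table}

\begin{lemma}
All the vectors $y_0$ and $y$ in Table \ref{tab:data} are admissible.
\end{lemma}

\begin{proof}
Corollary \ref{cor:test} applies to the entries without an asterisk.
For the others we compare classes in $P^\vee/P$ with those of the obstructing
vectors having the same value of $\Delta(\cdot)$.
The condition $2t\notin P$ needs a separate check only for the values $363$,
$640$ and $432$.

\underline{$d=44,47$.}
The three vectors $t(y)$ are congruent to $\pm(0,1,-1)$, that is, to $(0,-1,1)$
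or $(a,-1,1)$.
These are the two classes omitted in Lemma \ref{lem:list} (1).
Also $2t(y)\equiv\pm(a,0,0)\not\equiv0$.

\underline{$d=48,51$.}
Here $P\subset2\Z^3$, so the parities of the $t_i$ are constant on each class.
For $d=48$ we have $\pm t(y_0)=(2,-2,6)\equiv(-2,0,0)$, which has order $5$.
None of $(2,2,2)$, $(3,3,3)$, $(-1,1,1)$ is killed by $5$.
The vector $t(y)=t(L)/4$ has order $4$, whereas the value $640$ occurs only with
$t=0$.
For $d=51$ the entries of $t(y)$ are even, and those of $(1,-1,3)$ are odd.

\underline{$d=55$.}
Here $t_1-t_2$ mod $4$, $\,6t_0+t_1+t_2$ mod $9$ and $t_1+t_2$ mod $12$ are
constant on each class.
For $\pm t(y_0)=(-2,6,4)$ the first invariant is $2$.
For the listed vectors with value $448$ it is $0$ or odd.
For $t(y)$ the first invariant is odd and the second is $0$.
The listed vectors with value $432$ and odd first invariant are $(3,2,1)$ and
$(-1,2,1)$, and their second invariant is $\pm3$.
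Finally, the third invariant of $2t(y)$ is $6$.
\end{proof}

\subsection{Uniruledness}\label{ssec:uniruled}

We prove Theorem \ref{thm:1}.
The ``only if'' part is \eqref{eq:GHS}.
So let $d\le39$ or $d=41,44,45,47$.
Let $F\ne0$ be an $m$-regular modular form of weight $k$ for $\Lambda_g$, and
write $o(r,A)$ for its vanishing order along the Heegner divisor of type $(r,A)$.
We apply Theorem \ref{thm:ineq} to the data of \S\ref{ssec:data}.

If $d\le39$ or $d=41$, then $\varepsilon=1$ and the vectors $\gamma$, $y$ have the
same type. Hence $k\ge20m$.
In each of the other three cases we get two inequalities:
\begin{align*}
d=44:&\quad k+o(29,137)\ge20m+o(18,148),\\
&\quad k+o(18,148)\ge20m+o(29,137);\\[1mm]
d=45:&\quad k+o(35,145)\ge20m,\\
&\quad k+o(1,181)\ge19m+o(1,181)+o(35,145);\\[1mm]
d=47:&\quad k+o(43,157)\ge20m+o(33,149),\\
&\quad k+o(33,149)\ge19m+o(43,157).
\end{align*}
When we add them, the vanishing orders cancel. Thus in all cases
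\begin{equation}\label{eq:slope}
k\ge\tfrac{39}{2}\,m .
\end{equation}

Let $X$ be a smooth projective model of $\F_g$ as in \S\ref{sec:modular}.
If $X$ were not uniruled, $K_X$ would be pseudo-effective by \cite{BDPP}.
Then $K_X+\frac14\lambda$ would be big, and Lemma \ref{lem:pluri} would give a
nonzero $m$-regular form of weight $(19+\frac14)m$ for some $m$.
This contradicts \eqref{eq:slope}. \qed

\subsection{Spaces not of general type}\label{ssec:notGT}

We prove the first assertion of Theorem \ref{thm:2}.
The lower bound is contained in \eqref{eq:GHS}.
Let $d$ be one of $40$, $42$, $43$, $48$, $49$, $51$, $53$, $55$, and take the
corresponding row of Table \ref{tab:data}.
There $\varepsilon=0$, and the vectors $\gamma$, $y$ have the same type.
We add a vector $y'$ with $t(y')=(1,0,0)$ and $(y')^2\ll0$.
It is admissible, because $\Delta(y')>2\Delta$ and $(2,0,0)\notin P$.

Suppose that $K_X$ is big.
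Then for some even $m$ there is a nonzero $m$-canonical form which vanishes on
the Heegner divisor of $y'$.
By Lemma \ref{lem:pluri} it gives an $m$-regular modular form $F$ of weight $19m$
with $\ord_{y'}F>0$.
But Theorem \ref{thm:ineq} says that
\[
19m+\ord_\gamma F\ge19m+\ord_yF+\ord_{y'}F,
\]
and $\ord_\gamma F=\ord_yF$. This is a contradiction. \qed

\subsection{Quasi-pullbacks of $\Phi_{12}$}\label{ssec:Borcherds}

The remaining assertions are lower bounds for the Kodaira dimension.
Let $w$ be a primitive vector of square $-2d$ in the negative definite lattice
$E_8$, orthogonal to exactly $2N>0$ roots.
It defines an embedding of $\Lambda_g\simeq2U\oplus2E_8\oplus\Z w$ into
$2U\oplus3E_8$.
The quasi-pullback $F_w$ of the Borcherds form $\Phi_{12}$ is a cusp form of
weight $12+N$ and character $\det$.
Its zero divisor is cut out by the roots of $2U\oplus3E_8$ which are not
orthogonal to $\Lambda_g$.
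When $N=7$, it defines a canonical form on $X$ (\cite{BKPS}, \cite{Ko},
\cite{GHS}).

Let $d<r^2<4d$.
The Heegner divisor of type $(r,r^2)$ is defined by the primitive vector
$e+(r/2d)w$ of $\Lambda_g^\vee$, where $e\in2U$ is primitive isotropic.
Its square lies strictly between $-2$ and $-1/2$, so no higher multiple of it is
the projection of a root.
Hence $F_w$ vanishes on this divisor if and only if $|(\alpha,w)|=r$ for some root
$\alpha$ of $E_8$.

In the standard coordinates of $E_8$, consider the vectors
\begin{align*}
d=48:&\quad(0,1,1,1,2,2,2,9),&&(0,0,0,1,1,2,3,9),\\
d=55:&\quad\tfrac12(1,1,3,3,3,5,5,19),&&\tfrac12(-1,1,1,3,3,3,7,19).
\end{align*}
Each of them has $N=7$.
The largest pairing with a root is $11$ and $12$ for the two vectors with $d=48$,
and $12$ and $13$ for those with $d=55$.
So in each case the two canonical forms have different zero divisors.
Thus $p_g(X)\ge2$ and $\kappa(X)\ge1$.
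This completes the proof of Theorem \ref{thm:2}.

For $d=44,45,47$, the vectors
\[
\tfrac12(-1,1,1,1,3,5,5,17),\qquad\tfrac12(1,1,1,3,3,5,5,17),\qquad
(0,0,1,1,1,1,3,9)
\]
have $N=8$ and give cusp forms of weight $20$.
By \cite[Corollary 1.2]{Ma}, a nonzero cusp form of weight $k_0$ and character
$\det$ implies $\kappa(\F_{g,n})\ge0$ for all $n\ge k_0-19$.
For the other $g\ge43$ we have $\kappa(\F_g)\ge0$, and $\kappa(\F_{g,n})$ is
nondecreasing in $n$ (see \cite[\S1]{Ma}).
With Theorem \ref{thm:1}, this proves Corollary \ref{cor:pointed}. \qed

\end{document}
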